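# Smooth rigidity for 3-dimensional partially hyperbolic diffeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that topological conjugacy implies smooth conjugacy on open sets of diffeomorphisms. Consider the volume preserving partially hyperbolic diffeomorphisms of a closed 3-manifold which are not Anosov. On a $C^2$-open and $C^1$-dense set of them, every homeomorphism conjugating two nearby maps is a $C^1$ diffeomorphism. No matching of periodic data is assumed. Near time-one maps of Anosov flows the conjugacy has any prescribed finite smoothness. We also find open subsets of $\mathrm{Diff}^\infty(\mathbb T^3)$, with no constraint on volume, on which the same rigidity holds. The proof adapts the homoclinic asymptotics of Gogolev, Leguil and Rodriguez Hertz, with the center direction in place of time.

## 1. Overview

Let $M$ be a closed connected 3-manifold. Diffeomorphisms are $C^\infty$ unless we say otherwise. A diffeomorphism $f$ of $M$ is *partially hyperbolic* if $TM=E^s\oplus E^c\oplus E^u$ is a sum of continuous invariant line bundles such that, for some $n\ge1$, the norms $\mu_n(x),\nu_n(x),\lambda_n(x)$ of $Df^n(x)$ on these bundles satisfy
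$$\mu_n<\nu_n<\lambda_n,\qquad \mu_n<1<\lambda_n$$
everywhere. The bundles $E^s$ and $E^u$ are tangent to the strong foliations $W^s$ and $W^u$. Standard examples are time-one maps of Anosov flows and products $A\times\mathrm{Id}$ on $\mathbb T^2\times\mathbb S^1$, where $A$ is a hyperbolic automorphism.

An Anosov diffeomorphism is topologically conjugate to all its small perturbations, and these conjugacies are typically not differentiable. Anosov flows behave differently, because a conjugacy of flows must respect time. Gogolev, Leguil and Rodriguez Hertz [GLRH] proved that, on an open and dense set of transitive Anosov flows in dimension 3, conjugate nearby flows are smoothly conjugate. A diffeomorphism has no continuous time parameter for the conjugacy to respect. This raises the following problem.

**Question 1.1.** Is there a non-empty open set of diffeomorphisms on which every topological conjugacy is smooth? If so, how common is this behavior outside uniform hyperbolicity?

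We answer the first part affirmatively, and we settle the second part for volume preserving partially hyperbolic maps in dimension 3. Fix a smooth probability volume $m$ on $M$. Let $\mathcal P$ be the space of partially hyperbolic diffeomorphisms preserving $m$, and let $\mathcal N\subset\mathcal P$ consist of those which are not Anosov.

**Theorem A.** *There is a set $\mathcal U\subset\mathcal N$, $C^2$-open in $\mathcal P$ and $C^1$-dense in $\mathcal N$, with the following property. Each element of $\mathcal U$ has a $C^2$-neighborhood in $\mathcal P$ such that, for $f,g$ in this neighborhood, every homeomorphism $h$ with $h\circ f=g\circ h$ is a volume preserving $C^1$ diffeomorphism.*

Thus $\mathcal P$ has a $C^2$-open and $C^1$-dense subset in which every map is either structurally stable or rigid. In the rigid case all periodic multipliers, and the Lyapunov exponents of the volume, are locally topological invariants. The homeomorphism $h$ need not be close to the identity. For generic maps, $f$ and $g$ need not be close to each other either.

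**Theorem B.** *There are a set $\mathcal O\subset\mathcal N$, $C^1$-open in $\mathcal P$ and $C^1$-dense in $\mathcal N$, and a $C^\infty$-residual subset $\mathcal R\subset\mathcal O$, such that every topological conjugacy between two elements of $\mathcal R$ is a volume preserving $C^1$ diffeomorphism.*

Recall that $f$ is *dynamically coherent* if $E^s\oplus E^c$ and $E^c\oplus E^u$ are tangent to invariant foliations. Their intersection is the center foliation. We call $f$ *$r$-bunched* if, for some $n$, we have $\mu_n<\nu_n^j<\lambda_n$ everywhere for all integers $|j|\le r$.

**Addendum C.** *Let $\ell\ge1$. If $f$ is dynamically coherent and $(\ell+2)$-bunched, then the conjugacies in Theorems A and B are $C^\ell$ diffeomorphisms.*

For every $\ell$, the addendum applies on a $C^1$-neighborhood of $A\times\mathrm{Id}$, and on a $C^1$-neighborhood of the time-one map of any volume preserving Anosov flow [HPS]. These neighborhoods contain no Anosov diffeomorphisms.

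The phenomenon persists without an invariant volume.

**Theorem D.** *Let $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ and $\ell\ge1$. Every $C^1$-neighborhood of $A\times \mathrm{Id}$ in $\mathrm{Diff}^\infty(\mathbb T^3)$ contains a non-empty $C^2$-open set $\mathcal V$ such that every topological conjugacy between two elements of $\mathcal V$ is a $C^\ell$ diffeomorphism.*

## 2. Detailed statements of results

### 2.1. The rigidity problem and prior results

For Anosov diffeomorphisms of surfaces, a conjugacy is smooth once the multipliers of corresponding periodic points agree; see de la Llave [Ll]. For 3-dimensional Anosov flows, agreement of the periods is often enough. This was shown by Feldman and Ornstein [FO] for contact flows, by Gogolev and Rodriguez Hertz [GRH1] for volume preserving flows, and in [GLRH] for dissipative flows. Recent developments include [GS] in dimension 3 and [GL, GRH2] in higher dimension. In all these results some numerical data, periods or multipliers, match by assumption.

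It is also classical that a purely topological conjugacy can remember derivatives. Palis [Pa] found that, in the presence of a tangency, a ratio of logarithms of multipliers is a conjugacy invariant. A similar modulus is central to the work of Li and Turaev [LT] on heterodimensional cycles. Such invariants are attached to particular orbits. Smoothness of the whole conjugacy is known for many non-discrete groups and pseudogroups in dimension one [Na, ER]. For partially hyperbolic maps, accessibility and regularity of holonomies give smoothness in the center direction, by arguments of the kind developed by Wilkinson [Wi]. They give no information along the strong foliations.

To our knowledge, no open set of diffeomorphisms as in Question 1.1 was previously known.

### 2.2. Main technical result

For a hyperbolic periodic point $p$, write $V^s(p)$ and $V^u(p)$ for its stable and unstable manifolds. If the center is contracted at $p$, then $V^s(p)$ is a surface and $V^u(p)=W^u(p)$.

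**Definition 2.1.** Let $\mu<\nu<\lambda$ be the moduli of the multipliers of a periodic point $p$. We call $p$ *$s$-dominant* if $\nu<\min(1,\mu\lambda)$, and *$u$-dominant* if $\nu>\max(1,\mu\lambda)$.

Passing to $f^{-1}$ exchanges the two notions. If $f\in\mathcal P$, then $\mu\nu\lambda=1$, so every hyperbolic periodic point is of one of the two kinds. In Definition 3.2 we introduce an open *non-degeneracy* condition for such points.

**Theorem E.** *Let $f,g$ be partially hyperbolic diffeomorphisms of $M$, and let $h$ be a homeomorphism with $h\circ f=g\circ h$. Suppose that $f$ has periodic points $p,q$ such that:*

1. *$p$ and $h(p)$ are $s$-dominant, $q$ and $h(q)$ are $u$-dominant, and all four points are non-degenerate;*
2. *the stable and unstable manifolds of the orbit of $p$, and those of the orbit of $q$, are all dense.*

*Then $h$ sends strong stable and strong unstable leaves of $f$ onto those of $g$. It is uniformly $C^\infty$ along these leaves, and its leafwise derivatives $D^sh$ and $D^uh$ are continuous on $M$ and nowhere zero.*

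The hypotheses are symmetric in $f$ and $g$, because $h$ carries the dense manifolds in (2) to those of $h(p)$ and $h(q)$.

### 2.3. The idea of the proof

The starting point is the key formula of [GLRH]. For a flow, the periods of the orbits which shadow a homoclinic orbit satisfy
$$T_n=nT+T'+\xi\,\zeta\,\mu^n+o(\mu^n).$$
Here $\xi$ is a linearizing coordinate on the stable manifold. The number $\zeta$ is the difference between a template in the sense of Tsujii and Zhang [TZ], which records the position of $E^s$ along the unstable manifold, and its smooth model. A related expansion appears in [FMT].

We prove an analogous formula in which the delay in time is replaced by a displacement in the center direction. Two difficulties are new. First, a conjugacy of diffeomorphisms has no reason to preserve the strong foliations. We deduce that it does from periodic points of both indices. Second, there is no common clock, since $h$ may distort the center coordinate arbitrarily. We therefore count how many displacements of size $\mu^n$ are needed to cross a center interval of size $\nu^n$. This count is a topological invariant. The factor $\xi$ in the formula then forces $h$ to be affine along strong leaves. No Livshits theorem is needed.

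### 2.4. Further questions

Our results leave three points open.

1. Density in Theorem A is in the $C^1$ topology, because we use $C^1$ perturbations to create blenders. Does it hold in the $C^\infty$ topology?
2. We obtain only finite smoothness of $h$ in the center direction. Is $h$ always $C^\infty$?
3. Does Theorem A extend to higher dimension, or to all robustly transitive partially hyperbolic diffeomorphisms?

### 2.5. Structure of the paper

Section 3 collects the normal forms we need and defines non-degeneracy. The asymptotic formula is proved in Section 4, and Theorem E in Section 5. In Section 6 we treat the center direction, show that the hypotheses of Theorem E are typical, and prove the results of Section 1.

## 3. Background on normal forms and templates

### 3.1. Affine structures on strong leaves

We use the non-stationary linearization of Katok and Lewis [KL]; see also [Ka, Theorem 2.1].

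**Proposition 3.1.** *There are $C^\infty$ diffeomorphisms $\Phi_x\colon E^s(x)\to W^s(x)$, depending continuously on $x\in M$ in the $C^\infty$ topology on compact sets, such that*
$$\Phi_x(0)=x,\qquad D\Phi_x(0)=\mathrm{Id},\qquad f\circ\Phi_x=\Phi_{f(x)}\circ Df .$$

### 3.2. Linearization at an $s$-dominant point

Let $p$ be $s$-dominant. Let $F$ be an iterate of $f$ which fixes $p$ and has positive multipliers there. Then
$$0<\mu<\nu<1<\lambda,\qquad \nu/\lambda<\mu. \tag{3.1}$$

Belitskii's theorem [Be] states that a $C^2$ diffeomorphism is $C^1$ linearizable at a hyperbolic fixed point, provided that no eigenvalue has the same modulus as the product of a contracting and an expanding eigenvalue. Here $\mu\lambda$ and $\nu\lambda$ lie strictly between $\nu$ and $\lambda$, so the theorem applies. We obtain $C^1$ coordinates near $p$ in which
$$F(\xi,t,\eta)=(\mu\xi,\nu t,\lambda\eta).$$
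The $\eta$-axis lies in $W^u(p)$, and the plane $\{\eta=0\}$ lies in $V^s(p)$. Using $F$, we extend $(\xi,t)$ to global $C^1$ coordinates on $V^s(p)\cong\mathbb R^2$.

Two points of the same strong stable leaf in $V^s(p)$ approach each other at rate $O((\mu+\varepsilon)^n)$, for every $\varepsilon>0$. They therefore have the same coordinate $t$. Hence the strong stable leaves in $V^s(p)$ are the lines $\{t=\mathrm{const}\}$.

On each of these lines, $\xi$ is an affine parameter for the structure of Proposition 3.1:
$$\xi(\Phi_x(v))-\xi(x)=d\xi(v),\qquad x\in V^s(p),\ v\in E^s(x). \tag{3.2}$$
Indeed, the leafwise distance from $F^n(x)$ to $F^n(\Phi_x(v))$ is asymptotic to $|DF^nv|$. In the linear coordinates these two quantities are asymptotic to the same constant times $\mu^n|\xi(\Phi_x(v))-\xi(x)|$ and $\mu^n|d\xi(v)|$, respectively. The signs agree by continuity.

### 3.3. The smooth model of the template

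The planes in $T_yM$ which contain $E^u(y)$, for $y\in W^u(p)$, form a smooth surface. It is a circle bundle over $W^u(p)$, and $DF$ acts on it. The plane $E^s(p)\oplus E^u(p)$ is a fixed point of this action. Its eigenvalues are $\nu/\mu$, along the fiber, and $\lambda$.

Since $1<\nu/\mu<\lambda$, this fixed point has a smooth strong unstable curve, which is transverse to the fiber. The curve is the graph of a smooth invariant plane field
$$P(y)\supset E^u(y),\qquad y\in W^u(p).$$
The plane $P(y)$ is determined by $F$ near the arc $F^{-1}[p,y]$, where $[p,y]\subset W^u(p)$ is the arc joining $p$ to $y$. On compact arcs, $P$ depends continuously on $f$ in the $C^2$ topology, by continuous dependence of strong unstable manifolds [HPS].

The continuous plane field $E^s\oplus E^u$ along $W^u(p)$ plays the role of the template, and $P$ is its smooth model.

**Definition 3.2.** An $s$-dominant point $p$ is *non-degenerate* if there is a homoclinic point $y\in W^u(p)\cap V^s(p)$, $y\neq p$, with $E^s(y)\not\subset P(y)$. A $u$-dominant point is non-degenerate if it is non-degenerate for $f^{-1}$.

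**Lemma 3.3.** *In the linearizing coordinates, $P=\ker dt$ along the $\eta$-axis near $p$.*

*Proof.* Choose smooth coordinates $(a,w,b)$ near $p$ in which $V^s(p)$ is $\{b=0\}$, $W^s(p)$ is the $a$-axis, and $W^u(p)$ is the $b$-axis. Along the $b$-axis we have $P=\ker(dw-e(b)\,da)$, where $e$ is smooth and $e(0)=0$. After replacing $w$ with $w-e(b)a$, we may assume that $P=\ker dw$ there.

The restriction of $w\circ F$ to $\{w=0\}$ vanishes on both axes. Its $a$-derivative vanishes on the $b$-axis, because $P$ is invariant. Consequently,
$$w(F(z))=\big(\nu+O(d(z,p))\big)\,w(z)+O\big(a(z)^2|b(z)|\big). \tag{3.3}$$

Fix small $\xi_0\ne0$ and $\eta_0$. In the linearizing coordinates, consider the orbit segment
$$z_j=(\mu^j\xi_0,\,0,\,\lambda^{j-n}\eta_0),\qquad 0\le j\le n .$$
The two coordinate systems are bi-Lipschitz equivalent. Thus $a(z_j)=O(\mu^j)$, $b(z_j)=O(\lambda^{j-n})$ and $w(z_0)=O(\lambda^{-n})$. Moreover, $\sum_j d(z_j,p)$ is bounded independently of $n$. By (3.3) and (3.1),
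$$|w(z_n)|\le C\Big(\frac{\nu}{\lambda}\Big)^n+C\mu^n\sum_{j=0}^{n-1}\Big(\frac{\nu}{\mu\lambda}\Big)^{n-j}\mu^j=o(\mu^n).$$
Since $z_n=(\mu^n\xi_0,0,\eta_0)$ and $w$ vanishes on the $\eta$-axis, we get $dw(\partial_\xi)=0$ at $(0,0,\eta_0)$. So $P$ is spanned by $\partial_\xi$ and $\partial_\eta$. ∎

## 4. Asymptotic formula for center displacements

We keep the notation of Section 3.2. Let $y\in W^u(p)\cap V^s(p)$ be a homoclinic point. Replacing $y$ with a backward iterate under $F$, we may assume that it is as close to $p$ along $W^u(p)$ as we wish. This does not affect the condition $E^s(y)\not\subset P(y)$.

Let $S$ be a small neighborhood of $y$ in the surface $V^s(p)$. It is transverse to $E^u$. Sliding along local unstable leaves defines a holonomy map $H$ from a neighborhood of $p$ in $V^s(p)$ to $S$, with $H(p)=y$. Put
$$\tau=t\circ H,$$
where $t$ is the global coordinate on $V^s(p)$. The function $\tau$ is continuous, but in general it is not differentiable.

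**Proposition 4.1.** *There are constants $\kappa\neq0$ and $\zeta$ such that, uniformly for $\xi,\xi_0,\xi_1,t$ in bounded sets, as $n\to\infty$,*
$$\tau(F^n(\xi,t))=\tau(p)+\kappa\,t\,\nu^n+o(\nu^n), \tag{4.1}$$
$$\tau(F^n(\xi_1,t))-\tau(F^n(\xi_0,t))=(\xi_1-\xi_0)\,\zeta\,\mu^n+o(\mu^n). \tag{4.2}$$
*Moreover, $\zeta\neq0$ if and only if $E^s(y)\not\subset P(y)$.*

*Proof.* In the linearizing chart, $y=(0,0,\eta_0)$ and $E^u(y)=\mathbb R\partial_\eta$. Thus $S$ is a $C^1$ graph over a neighborhood of the origin in the $(\xi,t)$-plane. Let $\Theta(\xi,t)$ be the value of the global coordinate $t$ of $V^s(p)$ at the point of $S$ above $(\xi,t)$. The function $\Theta$ is $C^1$. Define $\zeta$ and $\kappa$ by
$$d\Theta(0,0)=\zeta\,d\xi+\kappa\,dt .$$

This linear form is non-zero, and its kernel is the projection of $E^s(y)$ along $\partial_\eta$. Since $y$ is close to $p$, the line $E^s(y)$ is close to $\mathbb R\partial_\xi$, so $\kappa\neq0$. By Lemma 3.3, $\zeta=0$ exactly when $E^s(y)\subset P(y)$.

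After applying a fixed iterate of $F$, we may assume that $(\xi,t)$ is close to the origin. The local unstable leaf of this point is then a graph
$$\eta\mapsto(\xi+O(\eta),\ t+O(\eta),\ \eta),$$
with uniform constants. Apply $F^n$ to the part where $|\eta|\le2|\eta_0|\lambda^{-n}$. The image is an arc in the unstable leaf of $F^n(\xi,t)$, of the form
$$\eta\mapsto\Big(\mu^n\xi+O\big((\mu/\lambda)^n\big),\ \nu^nt+O\big((\nu/\lambda)^n\big),\ \eta\Big),\qquad|\eta|\le2|\eta_0| .$$
Both error terms are $o(\mu^n)$ by (3.1). This arc meets $S$ at $H(F^n(\xi,t))$. Hence
$$\tau(F^n(\xi,t))=\Theta\big(\mu^n\xi+o(\mu^n),\ \nu^nt+o(\mu^n)\big).$$
As $\Theta$ is $C^1$, we have $\Theta(z_1)-\Theta(z_0)=d\Theta(0,0)(z_1-z_0)+o(|z_1-z_0|)$ when $z_0,z_1\to0$. Both formulas follow. ∎

## 5. Smoothness along the strong foliations

In this section we prove Theorem E. Objects associated with $g$ carry a bar.

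### 5.1. The conjugacy preserves the strong foliations

**Lemma 5.1.** *For every $x\in M$, we have $h(W^s(x))=\bar W^s(h(x))$ and $h(W^u(x))=\bar W^u(h(x))$.*

*Proof.* The center is expanded at $q$ and at $h(q)$. The strong stable leaves of these points are therefore their stable sets, which are defined topologically. So the first equality holds on the stable manifold of the orbit of $q$, which is dense.

Fix a small $\delta'>0$, and then a much smaller $\delta>0$. For $x$ in this dense set, $h$ maps the local leaf $W^s_\delta(x)$ to a path of small diameter inside a single leaf of $\bar W^s$. A leaf meets a foliation box in countably many plaques, so this path lies in one plaque. Thus
$$h(W^s_\delta(x))\subset\overline{\bar W^s_{\delta'}(h(x))}.$$
By continuity of the foliations, this inclusion holds for every $x\in M$. Hence $h$ maps leaves into leaves. The same argument applies to $h^{-1}$, which gives equality.

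For the unstable foliations, use $p$ in place of $q$. ∎

### 5.2. Counting center displacements

Take the same iterate $F=f^k$, $G=g^k$ at $p$ and at $h(p)$, and introduce the linear coordinates of Section 3.2 on both stable manifolds. By Lemma 5.1, the homeomorphism $h\colon V^s(p)\to \bar V^s(h(p))$ has the form
$$h(\xi,t)=(\varphi_t(\xi),\psi(t)),$$
where $\varphi_t$ and $\psi$ are homeomorphisms of $\mathbb R$.

**Proposition 5.2.** *Each map $\varphi_t$ is affine. The map $\psi$ is $C^1$, with non-vanishing derivative.*

*Proof.* Choose a homoclinic point $y$ of $p$ with $E^s(y)\not\subset P(y)$. Move it backward until Proposition 4.1 applies both to $y$ and to $h(y)$. Then $\zeta,\kappa,\bar\kappa\neq0$, but we know nothing yet about $\bar\zeta$. By Lemma 5.1, $h\circ H=\bar H\circ h$ near $p$. Therefore
$$\psi\circ\tau=\bar\tau\circ h. \tag{5.1}$$

Fix an interval $J=[t_1,t_2]$ and numbers $\xi_0\neq\xi_1$. We assume $\kappa>0$, the other case being symmetric, and we order $\xi_0,\xi_1$ so that $(\xi_1-\xi_0)\zeta>0$. For large $n$ put
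$$\sigma^i_n(t)=\tau(F^n(\xi_i,t)),\qquad i=0,1,\quad t\in J .$$

We define an increasing sequence $s_0<s_1<\dots<s_N$ as follows. Start with $s_0=\sigma_n^0(t_1)$. If $s_j\le\sigma_n^0(t_2)$, use the intermediate value theorem to choose $t\in J$ with $\sigma^0_n(t)=s_j$, and set $s_{j+1}=\sigma^1_n(t)$. Stop at the first index $N=N_n$ with $s_N>\sigma^0_n(t_2)$.

By (4.2), each step has length $(|\zeta||\xi_1-\xi_0|+o(1))\mu^n$. By (4.1), the interval to be crossed has length $(|\kappa||J|+o(1))\nu^n$. Since $\mu<\nu$,
$$N_n=\Big(\frac\nu\mu\Big)^n\left(\frac{|\kappa|\,|J|}{|\zeta|\,|\xi_1-\xi_0|}+o(1)\right). \tag{5.2}$$

Now apply $\psi$ to the sequence. By (5.1),
$$\psi(\sigma_n^i(t))=\bar\tau\big(G^n(\varphi_t(\xi_i),\psi(t))\big).$$
Let $\alpha(t)=|\varphi_t(\xi_1)-\varphi_t(\xi_0)|$, a continuous positive function. By (4.2) for $g$, the image of a step with parameter $t$ has length $(|\bar\zeta|\alpha(t)+o(1))\bar\mu^n$, uniformly in $t\in J$.

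The map $\psi$ is monotone, so these lengths add up to $|\psi(s_N)-\psi(s_0)|$. This sum differs from $|\psi(\sigma^0_n(t_2))-\psi(\sigma_n^0(t_1))|$ by at most one step. By (4.1) for $g$, it equals $(|\bar\kappa||\psi(J)|+o(1))\bar\nu^n$. Together with (5.2), this gives
$$\Big(\frac{\bar\nu}{\bar\mu}\Big)^n\Big(|\bar\kappa|\,|\psi(J)|+o(1)\Big)=\Big(\frac\nu\mu\Big)^n\frac{|\kappa|\,|J|}{|\zeta|\,|\xi_1-\xi_0|}\Big(|\bar\zeta|\,\alpha_n+o(1)\Big), \tag{5.3}$$
where $\min_J\alpha\le\alpha_n\le\max_J\alpha$.

It follows that $\bar\nu/\bar\mu\le\nu/\mu$. The point $h(p)$ is also non-degenerate, so we can exchange $f$ and $g$, using another homoclinic point. This gives the opposite inequality. The exponential factors in (5.3) therefore cancel. In particular $\bar\zeta\neq0$, and with $K=|\kappa\bar\zeta|/|\bar\kappa\zeta|>0$ we obtain
$$K\,\frac{\min_J\alpha}{|\xi_1-\xi_0|}\ \le\ \frac{|\psi(J)|}{|J|}\ \le\ K\,\frac{\max_J\alpha}{|\xi_1-\xi_0|}.$$

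Let $J$ shrink to a point $t$. We find that $\psi$ is differentiable at $t$ and that
$$|\psi'(t)|=K\,\frac{|\varphi_t(\xi_1)-\varphi_t(\xi_0)|}{|\xi_1-\xi_0|}.$$
The right side is positive and continuous in $t$. The left side does not depend on $\xi_0$ and $\xi_1$. Since $\varphi_t$ is monotone, it is affine. ∎

### 5.3. Proof of Theorem E

By Lemma 5.1, the map
$$L_x=\bar\Phi_{h(x)}^{-1}\circ h\circ\Phi_x\colon E^s(x)\to\bar E^s(h(x))$$
is a homeomorphism for every $x\in M$. It depends continuously on $x$, uniformly on compact sets.

By Proposition 5.2 and (3.2), $L_x$ is linear when $x\in V^s(p)$. The relation $L_{f(x)}\circ Df=Dg\circ L_x$ extends this to the stable manifold of the whole orbit of $p$, which is dense. A limit of linear maps is linear, so $L_x$ is a linear isomorphism for every $x$. The identity
$$h|_{W^s(x)}=\bar\Phi_{h(x)}\circ L_x\circ\Phi_x^{-1}$$
shows that $h$ is uniformly $C^\infty$ along $W^s$, with $D^sh(x)=L_x$.

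The statement for $W^u$ follows by applying the same argument to $f^{-1}$, $g^{-1}$ and $q$. ∎

We record a consequence. The derivatives $D^sh$ and $D^uh$ are bounded above and away from zero. Hence there is $C>1$ such that, for all $x$ and $n$,
$$C^{-1}\le\frac{\bar\mu_n(h(x))}{\mu_n(x)}\le C,\qquad C^{-1}\le\frac{\bar\lambda_n(h(x))}{\lambda_n(x)}\le C. \tag{5.4}$$

## 6. Proofs of the main results

### 6.1. The center direction in the volume preserving case

The next proposition does not require a center foliation.

**Proposition 6.1.** *In the setting of Theorem E, suppose that $f,g\in\mathcal P$ are ergodic with respect to $m$, and that $\int\log\nu_1\,dm\neq0$ for $f$. Then $h$ is a volume preserving $C^1$ diffeomorphism.*

*Proof.* **Step 1: $h$ preserves $m$.** The measure $h_*m$ is ergodic for $g$, and has the same entropy as $(f,m)$. By (5.4), it has the same strong stable and strong unstable exponents. For both measures the three exponents add up to zero, because $f$ and $g$ preserve volume. Thus the center exponents also agree, and they are non-zero.

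Pesin's entropy formula holds for $(f,m)$ and $(f^{-1},m)$. It therefore holds for $(g,h_*m)$ and $(g^{-1},h_*m)$. By a theorem of Ledrappier [Le], an ergodic measure of a $C^2$ diffeomorphism which has no zero exponent, and satisfies the entropy formula in both time directions, is absolutely continuous. Since $m$ is ergodic for $g$, we get $h_*m=m$.

**Step 2: $h$ is Lipschitz.** Let
$$\omega(\varepsilon)=\max\{d(h(x),h(y)):d(x,y)\le\varepsilon\}.$$
This function is subadditive, so $\omega(R\varepsilon)\le(R+1)\,\omega(\varepsilon)$ for all $R>0$. Also $\omega(\varepsilon)\ge\varepsilon/C$, because $h$ is bi-Lipschitz along strong leaves.

For nearby points $a,b$, write $v(a,b)=\exp_a^{-1}(b)$. Let $v^s,v^c,v^u$ be its components in the splitting at $a$. We use the splitting of $f$ in the source of $h$, and that of $g$ in the target. Fix $\theta>0$. We claim that, if $\varepsilon$ is small enough and $d(x,y)\le\varepsilon$, then
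$$|v^*(h(x),h(y))|\le C\varepsilon+\theta\,\omega(\varepsilon),\qquad *=s,c,u. \tag{6.1}$$
Taking $\theta=1/6$ then gives $\omega(\varepsilon)\le6C\varepsilon$ for small $\varepsilon$, as desired.

*The unstable component.* Move $y$ along its unstable leaf, by a distance $O(\varepsilon)$, to a point $y_1$ with $v^u(x,y_1)=0$. By Theorem E, $d(h(y),h(y_1))=O(\varepsilon)$. So it suffices to estimate $v^u(h(x),h(y_1))$.

Fix $n$. For small $\varepsilon$ we have $d(f^n(x),f^n(y_1))\le C\nu_n(x)\varepsilon$, with $C$ independent of $n$. Therefore
$$d\big(g^n(h(x)),g^n(h(y_1))\big)\le C(1+\nu_n(x))\,\omega(\varepsilon).$$
On the other hand,
$$v\big(g^n(h(x)),g^n(h(y_1))\big)=Dg^n\,v(h(x),h(y_1))+O_n(\omega(\varepsilon)^2).$$
Taking unstable components and using (5.4), we obtain
$$|v^u(h(x),h(y_1))|\le C\,\frac{1+\nu_n(x)}{\lambda_n(x)}\,\omega(\varepsilon)+O_n(\omega(\varepsilon)^2).$$
The fraction tends to zero uniformly in $x$ as $n\to\infty$. Choosing first $n$ and then $\varepsilon$ proves (6.1) for $*=u$. The case $*=s$ follows by reversing time.

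*The center component.* Put $D=|v^c(h(x),h(y))|$ and $r=R\,\omega(\varepsilon)$, where $R$ is a large fixed constant. Use exponential coordinates $(\xi,t,\eta)$ at $x$ and at $h(x)$, with axes along the respective splittings. In the balls of radius $O(r)$, the strong leaves make an angle $o(1)$ with the corresponding axes as $\varepsilon\to0$, uniformly in $x$.

Let $\gamma\colon[0,1]\to M$ be the geodesic from $x$ to $y$. For $|\xi|,|\eta|\le r$, start at $h(\gamma(s))$, move a signed distance $\eta$ along $\bar W^u$, and then a signed distance $\xi$ along $\bar W^s$. This defines a continuous map
$$\Gamma(\xi,s,\eta)=h(\gamma(s))+(\xi,0,\eta)+o(r).$$

The coordinates of $h(\gamma(s))$ are at most $r/4$ in absolute value if $R$ is large. Its $t$-coordinate goes from $0$ to $\pm D$. By the Poincaré–Miranda theorem, the image of $\Gamma$ contains the box in which $|\xi|,|\eta|\le r/2$ and $t$ ranges over an interval of length $D-o(r)$, provided this length is positive. The image thus has volume at least $C^{-1}r^2(D-o(r))$.

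Its preimage under $h$ consists of points reached from $\gamma$ by an unstable arc and a stable arc, each of length at most $Cr$. These points lie in the box
$$|\xi|,|\eta|\le Cr,\qquad |t|\le C\varepsilon+o(r).$$
By Step 1 the two sets have the same volume. Hence $D\le C\varepsilon+o(r)$, which proves (6.1) for $*=c$.

**Step 3: $h$ is $C^1$.** By Rademacher's theorem, $h$ is differentiable on an invariant set of full measure, where $Dh$ is bounded. On $E^s$ and $E^u$ the derivative equals $D^sh$ and $D^uh$.

If $e\in E^c(x)$, then
$$|Dg^nDh\,e|=|Dh\,Df^ne|=O(\nu_n(x))=o(\lambda_n(x)).$$
By (5.4), $Dh\,e$ has no unstable component. Reversing time shows that it has no stable component either. So $Dh$ preserves the splitting.

By Step 1, $\det Dh=\pm1$ almost everywhere with respect to $m$. In local charts the sign is constant, since it is the local degree of the homeomorphism $h$. Therefore the center derivative is determined by $D^sh$, $D^uh$ and the two splittings, all of which are continuous. So $Dh$ agrees almost everywhere with a continuous field of isomorphisms. A Lipschitz homeomorphism with this property is a $C^1$ diffeomorphism. ∎

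### 6.2. The center direction under bunching

Recall that $f$ is *accessible* if any two points can be joined by a path made of finitely many arcs in strong stable and strong unstable leaves. The following argument uses accessibility in the manner of [Wi].

**Proposition 6.2.** *In the setting of Theorem E, suppose that $f$ and $g$ are dynamically coherent and $(\ell+2)$-bunched. Suppose also that $f$ is accessible and that $h$ maps center leaves to center leaves. Then $h$ is a $C^\ell$ diffeomorphism.*

*Proof.* Under these assumptions the center, center-stable and center-unstable leaves are uniformly $C^{\ell+1}$. So are the local strong holonomies between center leaves, inside center-stable and center-unstable leaves [HPS, PSW, Wi].

Near $p$, the function $t$ is a $C^1$ coordinate on the center leaf of $p$, and likewise near $h(p)$. By Proposition 5.2, the restriction of $h$ to this leaf is a $C^1$ diffeomorphism near $p$. It conjugates two one-dimensional contractions of class $C^{\ell+1}$. Both are $C^{\ell+1}$ linearizable [St], and a $C^1$ conjugacy between linear contractions of the line is linear. Thus $h$ is $C^{\ell+1}$ on a center arc around $p$.

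Given $x\in M$, join $p$ to $x$ by a path of strong arcs. The holonomies along this path carry a small center arc around $p$ to a center arc around $x$. By Lemma 5.1, $h$ intertwines them with the corresponding holonomies of $g$. So $h$ is $C^{\ell+1}$ on a center arc around $x$.

Every small center arc near $x$ is the image of a piece of this arc under a short unstable holonomy followed by a short stable one. By compactness, $h$ is uniformly $C^{\ell+1}$ along center leaves.

Journé's lemma [Jo] says that a function which is uniformly $C^{\ell,\alpha}$ along two transverse foliations with uniformly $C^{\ell,\alpha}$ leaves is $C^{\ell,\alpha}$, for $0<\alpha<1$. Apply it first inside center-unstable leaves, and then to the center-unstable and strong stable foliations. This shows that $h$ is $C^\ell$. The same holds for $h^{-1}$. ∎

### 6.3. Density of invariant manifolds

We use the following known results.

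- **(a)** $C^\infty$ maps are $C^1$-dense among volume preserving $C^1$ diffeomorphisms [Av].
- **(b)** For partially hyperbolic maps with one-dimensional center, accessibility is $C^1$-open [Di]. It is dense in $\mathcal P$, and there it implies ergodicity [RRU].
- **(c)** The $C^1$-open condition $\int\log\nu_1\,dm\neq0$ is $C^1$-dense among volume preserving partially hyperbolic maps [BB].
- **(d)** A volume preserving diffeomorphism of $M$ which is not Anosov is a $C^1$-limit of volume preserving maps with two hyperbolic periodic points of different indices [AC].
- **(e)** If $f\in\mathcal P$ has hyperbolic periodic points $p$ and $q$, with contracting and expanding center respectively, then an arbitrarily $C^1$-small volume preserving perturbation creates a *blender* associated with $q$ [RRTU].

Blenders were introduced in [BD]. We need only one consequence of their definition. There are a non-empty open set $B\subset M$ and $L>0$ such that, for all $C^1$-nearby diffeomorphisms,
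$$\text{for every }x\in B,\ \text{the closed arc } W^u_L(x)\text{ meets the closure of the stable manifold of the orbit of }q. \tag{6.2}$$
Indeed, by the defining property of a blender, every center-unstable strip around such an arc meets this stable manifold, however thin the strip is.

Let $\mathcal O$ be the set of $f\in\mathcal P$ such that:

- $f$ is accessible and $\int\log\nu_1\,dm\ne0$;
- $f$ has hyperbolic periodic points $p$ and $q$, with contracting and expanding center respectively;
- there is a blender for $f$ associated with $q$, and a blender for $f^{-1}$ associated with $p$.

By (a)–(e), $\mathcal O$ is $C^1$-open in $\mathcal P$ and $C^1$-dense in $\mathcal N$. It is contained in $\mathcal N$, since $p$ and $q$ have different indices.

**Lemma 6.3.** *If $f\in\mathcal O$, then $p$ and $q$ satisfy condition (2) of Theorem E. Both have homoclinic points.*

*Proof.* Let $Z$ be a closed invariant set which meets $W^u(x)$ for all $x$ in some non-empty open set. By ergodicity, we can choose such an $x$ whose backward orbit accumulates on every point of $M$. Since $d(f^{-n}(x),Z)\to0$, we get $Z=M$.

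By (6.2), this applies to the closure of the stable manifold of the orbit of $q$. It also applies to the closure of the stable manifold of the orbit of $p$, because the unstable leaves of points near $p$ cross $V^s(p)$. Reversing time gives the other two manifolds.

By density, some leaf $W^u(f^j(p))$ crosses $V^s(p)$ at a point other than $p$, and it does so transversally. By the inclination lemma, the same is true of $W^u(f^{ij}(p))$ for every $i\ge1$. Taking $i$ equal to the period of $p$ gives a homoclinic point. The argument for $q$ is symmetric. ∎

### 6.4. Non-degeneracy is typical

**Lemma 6.4.** *Non-degeneracy of a periodic point persists under $C^2$-small perturbations in $\mathrm{Diff}^\infty(M)$. If $f\in\mathcal P$ and a hyperbolic periodic point $p$ has a homoclinic point, then $p$ becomes non-degenerate after an arbitrarily $C^\infty$-small perturbation in $\mathcal P$.*

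*Proof.* We may assume that $p$ is $s$-dominant. A homoclinic intersection is transverse, so it persists. Both $E^s$ and $P$ depend continuously on $f$ in the $C^2$ topology. This proves the first statement.

Suppose that $y$ is homoclinic and that $E^s(y)\subset P(y)$. The set $\bigcup_{j\ge1}f^{-j}[p,y]$ is compact and does not contain $y$. Choose a ball around $y$ which avoids this set and the rest of the closure of the orbit of $y$.

Let $\phi$ be a volume preserving diffeomorphism supported in this ball, with $\phi(y)=y$ and $D\phi(y)^{-1}E^s(y)\not\subset P(y)$. We can take $\phi$ arbitrarily $C^\infty$-close to the identity. To do so, use a small-time map of a compactly supported divergence-free vector field with a suitable linear part at $y$.

For $f\circ\phi$, the orbit of $y$, the arc $[p,y]$ and the plane $P(y)$ are unchanged. The strong stable line at $f(y)$ is unchanged too, since it depends only on the derivatives along the forward orbit. The new strong stable line at $y$ is thus $D\phi(y)^{-1}E^s(y)$, which does not lie in $P(y)$. ∎

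Say that $f\in\mathcal P$ has *property $(\ast_k)$* if all fixed points of $f^k$ are hyperbolic, and those which have homoclinic points are non-degenerate.

**Lemma 6.5.** *Let $r\in\{2,\infty\}$ and $k\ge1$. The $C^r$-interior of the set of maps with property $(\ast_k)$ is $C^r$-dense in $\mathcal P$.*

*Proof.* By the conservative Kupka–Smale theorem [Ro], a $C^\infty$-small perturbation in $\mathcal P$ makes all fixed points of $f^k$ hyperbolic. There are then finitely many of them, and for nearby maps the fixed points of the $k$-th iterate are exactly their continuations.

We treat these points one at a time. If a given point has no homoclinic point throughout some $C^r$-neighborhood, restrict to that neighborhood. Otherwise, create a homoclinic point by a $C^r$-small perturbation, apply Lemma 6.4, and restrict to a neighborhood on which the point is non-degenerate. ∎

### 6.5. Proofs of Theorems A and B and of Addendum C

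Let $f,g\in\mathcal O$ be conjugate by $h$. Let $p,q$ be the periodic points of $f$ from the definition of $\mathcal O$, and let $k$ be a common period. Suppose that both $f$ and $g$ have property $(\ast_k)$.

The points $h(p)$ and $h(q)$ are fixed by $g^k$, so they are hyperbolic. The dimension of a local stable manifold is a topological invariant. Hence $p$ and $h(p)$ are $s$-dominant, while $q$ and $h(q)$ are $u$-dominant. By Lemma 6.3, $p$ and $q$ have homoclinic points, and therefore so do their images. All four points are thus non-degenerate.

By Lemma 6.3 again, Theorem E applies. By (b) and Proposition 6.1, $h$ is a volume preserving $C^1$ diffeomorphism.

*Proof of Theorem A.* Let $\mathcal U$ be the set of maps in $\mathcal O$ which lie in the $C^2$-interior of property $(\ast_k)$, where $k$ is a common period of points $p,q$ as in the definition of $\mathcal O$. These points and their blenders persist, so the same $k$ works on a neighborhood. Thus $\mathcal U$ is $C^2$-open. It is $C^2$-dense in $\mathcal O$ by Lemma 6.5. The argument above applies to any two maps in a small $C^2$-neighborhood of an element of $\mathcal U$. ∎

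*Proof of Theorem B.* Let $\mathcal R$ be the set of maps in $\mathcal O$ which have property $(\ast_k)$ for every $k$. It is $C^\infty$-residual by Lemma 6.5, and the argument above applies to any two of its elements. ∎

*Proof of Addendum C.* We know that $h$ is $C^1$ and preserves the splitting. Hence $g$ is $(\ell+2)$-bunched, and it is dynamically coherent with the foliations obtained from those of $f$ by applying $h$. Now use Proposition 6.2. ∎

### 6.6. Proof of Theorem D

We work in a small $C^1$-neighborhood of $A\times\mathrm{Id}$. By [HPS], every map $f$ in it is dynamically coherent, $(\ell+2)$-bunched, and leaf conjugate to $A\times\mathrm{Id}$ by a homeomorphism close to the identity.

Since $A$ has only one fixed point, $f$ has exactly one invariant center circle $\mathcal C$, and $\mathcal C$ contains all fixed points of $f$. The union of the strong stable leaves through $\mathcal C$ is a center-stable leaf. It is dense, because the stable manifold of the fixed point of $A$ is dense. The same holds for strong unstable leaves.

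**Construction of $\mathcal V$.** Use coordinates $(x_1,x_2,\theta)$ on $\mathbb T^3$, and let
$$Q=\chi(x_1,x_2)\,x_1\sin2\pi\theta,$$
where $\chi$ is a bump function equal to $1$ near the origin. The vector field $(-\partial_\theta Q,\,0,\,\partial_{x_1}Q)$ is divergence-free. On $\{0\}\times\mathbb S^1$ it equals $\sin2\pi\theta\,\partial_\theta$.

Compose $A\times\mathrm{Id}$ with a small-time map of this field. The resulting map belongs to $\mathcal P$. Its restriction to $\mathcal C$ has exactly two fixed points, an attracting point $p$ and a repelling point $q$, and both are hyperbolic. This property is $C^1$-open.

By Section 6.3 and Lemma 6.4, a further perturbation gives a map $f_0\in\mathcal O$ whose blenders are associated with $p$ and $q$, and for which both points are non-degenerate. Let $\mathcal V$ be a small $C^2$-neighborhood of $f_0$ in $\mathrm{Diff}^\infty(\mathbb T^3)$. Every $f\in\mathcal V$ is accessible. Its fixed points $p$ and $q$ are non-degenerate, and they are $s$-dominant and $u$-dominant respectively.

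**Density of the invariant manifolds.** Let $f\in\mathcal V$. The surface $V^s(p)$ contains all strong stable leaves through $\mathcal C\setminus\{q\}$, so it is dense. Similarly, $V^u(q)$ is dense.

For $f_0$, the leaf $W^u(p)$ is dense by Lemma 6.3, so it meets the open set $B$ in (6.2). This remains true for $f$ if $\mathcal V$ is small. Let $x\in V^s(p)$. Arcs of bounded length in $W^u(f^n(x))$ converge to an arc of $W^u(p)$ which meets $B$. By (6.2), for large $n$ the leaf $W^u(f^n(x))$ meets $\overline{W^s(q)}$ within bounded leafwise distance of $f^n(x)$.

Applying $f^{-n}$ and letting $n\to\infty$ shows that $x\in\overline{W^s(q)}$. Hence $W^s(q)$ is dense. By symmetry, so is $W^u(p)$.

**Conclusion.** Let $h$ conjugate two maps $f,g\in\mathcal V$. It sends fixed points to fixed points and preserves their indices. So all the hypotheses of Theorem E hold.

It remains to check that $h$ preserves center leaves. Lift everything to $\mathbb R^3$. Two points lie on the same lifted center leaf if and only if their orbits stay at bounded distance for all $n\in\mathbb Z$. Indeed, distinct leaves separate in the future or in the past, by the leaf conjugacy and the hyperbolicity of $A$. Conversely, suppose that $y$ lies on the leaf of $x$. Then $y$ lies between two vertical integer translates of $x$ on this leaf, and iteration preserves this relation, so the two orbits stay at bounded distance.

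A lift of $h$ and its inverse are uniformly continuous, so they preserve the property of staying at bounded distance. Thus $h$ maps center leaves to center leaves. By Proposition 6.2, $h$ is a $C^\ell$ diffeomorphism. ∎

## References

[AC] A. Arbieto, T. Catalan, *Hyperbolicity in the volume-preserving scenario*, Ergodic Theory Dynam. Systems 33 (2013).

[Av] A. Avila, *On the regularization of conservative maps*, Acta Math. 205 (2010).

[BB] A. Baraviera, C. Bonatti, *Removing zero Lyapunov exponents*, Ergodic Theory Dynam. Systems 23 (2003).

[Be] G. Belitskii, *Functional equations and conjugacy of local diffeomorphisms of a finite smoothness class*, Funct. Anal. Appl. 7 (1973).

[BD] C. Bonatti, L. Díaz, *Persistent nonhyperbolic transitive diffeomorphisms*, Ann. of Math. 143 (1996).

[Di] P. Didier, *Stability of accessibility*, Ergodic Theory Dynam. Systems 23 (2003).

[ER] A. Eskif, J. Rebelo, *Global rigidity of conjugations for locally non-discrete subgroups of* $\mathrm{Diff}^\omega(S^1)$, J. Mod. Dyn. 15 (2019).

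[FO] J. Feldman, D. Ornstein, *Semirigidity of horocycle flows over compact surfaces of variable negative curvature*, Ergodic Theory Dynam. Systems 7 (1987).

[FMT] M. Field, I. Melbourne, A. Török, *Stability of mixing and rapid mixing for hyperbolic flows*, Ann. of Math. 166 (2007).

[GL] A. Gogolev, M. Leguil, *Deformation and perturbative rigidity near de la Llave examples*, arXiv:2601.08593.

[GLRH] A. Gogolev, M. Leguil, F. Rodriguez Hertz, *Smooth rigidity for 3-dimensional dissipative Anosov flows*, arXiv:2510.23872.

[GRH1] A. Gogolev, F. Rodriguez Hertz, *Smooth rigidity for 3-dimensional volume preserving Anosov flows and weighted marked length spectrum rigidity*, preprint (2022).

[GRH2] A. Gogolev, F. Rodriguez Hertz, *Symplecto-rigidity and bootstrap for Anosov symplectomorphisms and contact Anosov flows*, arXiv:2609.10769.

[GS] R. Gu, Y. Shi, *The Teichmüller space of a 3-dimensional Anosov flow*, arXiv:2602.04249.

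[HPS] M. Hirsch, C. Pugh, M. Shub, *Invariant manifolds*, Lecture Notes in Math. 583, Springer, 1977.

[Jo] J.-L. Journé, *A regularity lemma for functions of several variables*, Rev. Mat. Iberoamericana 4 (1988).

[Ka] B. Kalinin, *Non-stationary normal forms for contracting extensions*, arXiv:2006.12662.

[KL] A. Katok, J. Lewis, *Local rigidity for certain groups of toral automorphisms*, Israel J. Math. 75 (1991).

[Le] F. Ledrappier, *Propriétés ergodiques des mesures de Sinaï*, Publ. Math. IHÉS 59 (1984).

[LT] D. Li, D. Turaev, *Persistence of heterodimensional cycles*, Invent. Math. 236 (2024).

[Ll] R. de la Llave, *Smooth conjugacy and S-R-B measures for uniformly and non-uniformly hyperbolic systems*, Comm. Math. Phys. 150 (1992).

[Na] I. Nakai, *Separatrices for non solvable dynamics on* $(\mathbb C,0)$, Ann. Inst. Fourier 44 (1994).

[Pa] J. Palis, *A differentiable invariant of topological conjugacies and moduli of stability*, Astérisque 51 (1978).

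[PSW] C. Pugh, M. Shub, A. Wilkinson, *Hölder foliations*, Duke Math. J. 86 (1997).

[Ro] R. C. Robinson, *Generic properties of conservative systems*, Amer. J. Math. 92 (1970).

[RRTU] F. Rodriguez Hertz, M. A. Rodriguez Hertz, A. Tahzibi, R. Ures, *Creation of blenders in the conservative setting*, Nonlinearity 23 (2010).

[RRU] F. Rodriguez Hertz, M. A. Rodriguez Hertz, R. Ures, *Accessibility and stable ergodicity for partially hyperbolic diffeomorphisms with 1D-center bundle*, Invent. Math. 172 (2008).

[St] S. Sternberg, *Local $C^n$ transformations of the real line*, Duke Math. J. 24 (1957).

[TZ] M. Tsujii, Z. Zhang, *Smooth mixing Anosov flows in dimension three are exponentially mixing*, Ann. of Math. 197 (2023).

[Wi] A. Wilkinson, *The cohomological equation for partially hyperbolic diffeomorphisms*, Astérisque 358 (2013).
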